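\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\To}{\rightrightarrows}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\nn}{\mathbf n}
\newcommand{\At}{\widetilde A}
\newcommand{\qede}{\hspace*{\fill}$\Diamond$}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\gra}{gra}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\bd}{bdry}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

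\begin{document}

\title{\sffamily Structure theory for quasimonotone operators:\\ the theorems of Mignot and Alexandrov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We extend Mignot's differentiability theorem from monotone operators to all quasimonotone operators on $\RR^n$, with no assumption on domain, continuity or maximality. At almost every point the direction of the operator is unique and has a first-order expansion, in which displacement along that direction is measured by its square root. This scale is optimal. The proof identifies the graph, through a Minty parametrization, with an intrinsic Lipschitz graph in the Heisenberg group. We deduce Alexandrov's theorem for the level sets of any quasiconvex function at Lebesgue almost every point, and the almost everywhere existence of the Slutsky matrix under the weak axiom of revealed preference and the budget identity alone. We also give a reconstruction formula of Borwein--Yao type and a short proof of Vittone's Rademacher theorem.
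\end{abstract}

\section{Introduction}

Throughout, $X:=\RR^n$ with $n\geq2$, and $X$ is identified with its dual. We write $B_X$ for the closed unit ball, $S_X$ for the unit sphere, and $\vol$ for Lebesgue measure, to which ``almost every'' always refers. For a closed convex set $C$, the \emph{normal cone} and the \emph{tangent cone} at $x\in C$ are $N_C(x)$ and $T_C(x)$. For $Y\subseteq X$ we put $\cone Y:=\RR_+\conv Y$. A linear map $H$ is \emph{monotone} if $\scal{Hh}{h}\geq0$ for all $h$.

An operator $A\colon X\To X$ is \emph{quasimonotone} if $\scal{y-x}{x^*}>0$ implies $\scal{y-x}{y^*}\geq0$ for points $(x,x^*)$ and $(y,y^*)$ of its graph $\gra A$ \cite{KS}. Equivalently,
\begin{equation}\label{qm}
\min\big\{\scal{y-x}{x^*},\scal{x-y}{y^*}\big\}\leq0,\quad\forall (x,x^*),(y,y^*)\in\gra A.
\end{equation}
It is \emph{cyclically quasimonotone} \cite{DH} if $\min_i\scal{x_{i+1}-x_i}{x_i^*}\leq0$ whenever $(x_i,x_i^*)\in\gra A$ for $1\le i\le m$ and $x_{m+1}=x_1$. Examples of quasimonotone operators are monotone and pseudomonotone operators, the normals to the sublevel sets of a quasiconvex function, and, up to sign, demand correspondences that satisfy the weak axiom of revealed preference.

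Condition \eqref{qm} survives multiplication of $A$ by an arbitrary positive function, so only the direction of $A$ can be regular. We define the \emph{direction operator} $\At\colon X\To S_X$ and its domain by
\[
\gra\At:=\overline{\big\{(x,x^*/\|x^*\|)\mid (x,x^*)\in\gra A,\ x^*\neq0\big\}},\qquad D_A:=\dom\At .
\]
Thus $D_A$ is the closure of the set where $A$ takes a nonzero value. The operator $\At$ inherits quasimonotonicity and cyclic quasimonotonicity from $A$. For $S\subseteq D_A$, we let $\At_S(x)$ be the set of limits of sequences $\nu_k\in\At x_k$ with $x_k\in S$ and $x_k\to x$.

We call $N\colon X\To S_X$ \emph{horizontally differentiable} at $x$ if $Nx$ is a singleton $\{\nu\}$ and there is a linear map $H\colon\nu^\perp\to\nu^\perp$ such that
\begin{equation}\label{hd}
\mu=\nu+Hh+o\big(\|h\|+|\sigma|^{1/2}\big),\quad\text{for }\mu\in N(x+h+\sigma\nu),\ h\in\nu^\perp,\ \sigma\in\RR,
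\end{equation}
uniformly in $\mu$ as $(h,\sigma)\to0$. We then call $H$ a \emph{horizontal derivative}.

The local structure of a monotone operator on $X$ is well understood. Its graph has Minty's Lipschitz parametrization \cite{Minty}. It is single-valued \cite{Zar,Zaj} and differentiable \cite{Mignot} almost everywhere on its domain, and the latter fact contains Alexandrov's theorem \cite{Alex}; see also \cite{AA}. Borwein and Yao \cite[Theorem~4.7 and Corollary~4.9]{BY} showed that a maximally monotone operator whose domain has interior points can be rebuilt from any dense set of them, and in finite dimensions from its points of differentiability.

Much less is known under \eqref{qm}. Crouzeix \cite{Cr} proved that quasiconvex functions are differentiable almost everywhere. Aussel and Eberhard \cite{AEb} studied when a quasimonotone operator has a single direction on a dense set. The integration of quasimonotone operators is studied in \cite{DH,DP}. Results on the derivative of the operator, such as \cite{CF,KMS}, assume that it exists. Almost everywhere differentiability of demand was obtained in \cite{Rader,MPW} under concavity, separability or Lipschitz hypotheses. We know of no general counterpart to Mignot's theorem, and its literal statement is false for quasimonotone operators (Example~\ref{ex:sharp}).

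Our main result, Theorem~\ref{main}, supplies the counterpart: \emph{for every quasimonotone $A$, the operator $\At$ is horizontally differentiable at almost every point of $D_A$, and its derivative is monotone and locally integrable.} The link that makes this possible is that the Minty transform of $\gra\At$ is locally an intrinsic Lipschitz graph in the Heisenberg group, in the sense of Franchi, Serapioni and Serra Cassano \cite{FSS1}. Rademacher's theorem for such graphs was proved in \cite{FSS2} in codimension one, and by Vittone \cite{Vit} in general, using currents and Rumin's complex. We include a short proof of Vittone's theorem which uses neither.

Section~\ref{s:aux} gathers the tools we need. Section~\ref{s:lip} treats intrinsically Lipschitz maps. Section~\ref{s:main} contains the Minty parametrization, the main theorem and the reconstruction formula (Theorem~\ref{recon}). In Section~\ref{s:app} we apply the main theorem to quasiconvex functions and to demand, and show that the exponent $1/2$ in \eqref{hd} is optimal.

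\section{Preliminary results}\label{s:aux}

The first four facts are classical.

\begin{fact}[Covering and differentiation]\label{f:leb}
\emph{(See \cite[Chapters~1 and~2]{Hei}.)}
Let $\rho$ be a metric on $X$ that induces the usual topology. Suppose that its balls $B_\rho(a,r)$ are bounded and have volume comparable to $r^{n+1}$, uniformly in $a$ and $r$.
\begin{enumerate}
\item Any family of balls with bounded radii has a countable disjoint subfamily whose fivefold enlargements cover the union of the family.
\item If $g$ is locally integrable, then for almost every $a$ the mean of $|g-g(a)|$ over $B_\rho(a,r)$ tends to $0$ as $r\downarrow0$.
\end{enumerate}
\end{fact}

\begin{fact}[McShane]\label{f:mcs}
\emph{(See \cite[Theorem~6.2]{Hei}.)}
A real-valued Lipschitz function on a subset of a metric space extends to the whole space with the same constant.
\end{fact}

\begin{fact}[Rockafellar]\label{f:cyc}
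\emph{(See \cite[Section~24]{Rock}.)}
A linear map $H$ on a Euclidean space is symmetric if $\sum_i\scal{Hh_i}{h_{i+1}-h_i}\leq0$ for every finite cycle $h_1,\dots,h_m,h_{m+1}=h_1$.
\end{fact}

\begin{fact}\label{f:tan}
\emph{(See \cite[Proposition~4.1.7]{AE}.)}
If $C$ is closed and convex with $\inte C\neq\varnothing$ and $x\in C$, then $\inte T_C(x)=\bigcup_{\lambda>0}\lambda(\inte C-x)$.
\end{fact}

The next lemma rests on an argument of Dafermos \cite{Daf}, which was applied to intrinsic graphs of codimension one in \cite{BCS}.

\begin{lemma}[Entire solutions of Burgers' equation]\label{l:burg}
Let $m\in\RR$, and let $u\colon\RR^2\to\RR$ be continuous with $\partial_\xi u+\partial_t(u^2/2)=m$ in the sense of distributions. Then $u(\xi,t)=m\xi+c$ for some constant $c$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a $C^1$ solution of $\gamma'=u(\xi,\gamma)$ on an open interval, and let $\chi\geq0$ be a test function on that interval. For $\zeta\in C^1_c(\RR)$ we test the equation with $\chi(\xi)\zeta(t-\gamma(\xi))$. Since $\int\zeta'=0$, this gives
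\[
\iint (u\chi'+m\chi)\,\zeta(t-\gamma)+\tfrac12(u-\gamma')^2\chi\,\zeta'(t-\gamma)\;dt\,d\xi=0 .
\]
Fix $\varepsilon\neq0$, and let $\zeta$ approach the uniform probability density on the interval with endpoints $0$ and $\varepsilon$. We obtain
\[
\int\Big(\frac{\chi'}{\varepsilon}\int_0^\varepsilon u(\xi,\gamma+s)\,ds+m\chi\Big)d\xi
=\frac1{2\varepsilon}\int\big(u(\xi,\gamma+\varepsilon)-\gamma'\big)^2\chi\,d\xi .
\]
The right side is nonnegative for $\varepsilon>0$ and nonpositive for $\varepsilon<0$. Letting $\varepsilon\to0$ from both sides yields $\int(\gamma'\chi'+m\chi)=0$. Hence $\gamma''=m$.

By Peano's theorem a maximal solution passes through every point. Being a polynomial, it is defined on all of $\RR$. The difference of two such solutions is affine, and wherever it vanishes its derivative vanishes too. So the difference is constant. Thus $\gamma'=m\xi+c$ with the same $c$ for all solutions.
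\end{proof}

We also need an adaptation of the cone argument used for monotone operators in \cite{Zaj}; compare \cite{AEb}.

\begin{lemma}[Uniqueness of the direction]\label{l:single}
Let $A\colon X\To X$ be quasimonotone, and let $\Sigma$ be the set of points where $\At$ has more than one value. Then $\Sigma$ is an $F_\sigma$ set covered by countably many Lipschitz hypersurfaces, and so $\vol\Sigma=0$. If $\At x=\{\nu\}$, $y_k\to x$ and $\mu_k\in\At y_k$, then $\mu_k\to\nu$.
\end{lemma}

\begin{proof}
Distinct unit vectors $\nu,\mu$ satisfy $\scal{\nu-\mu}{\nu}>0>\scal{\nu-\mu}{\mu}$. Hence $\Sigma$ is the union of the closed sets
\[
\Sigma_{e,k}:=\big\{x\in D_A\mid \max\scal{e}{\At x}\geq1/k,\ \min\scal{e}{\At x}\leq-1/k\big\},
\]
where $k\in\NN$ and $e$ runs through a countable dense subset of $S_X$. Let $x,y\in\Sigma_{e,k}$ and $y-x=h+se$ with $h\perp e$. If $s>k\|h\|$, there are $\nu\in\At x$ and $\mu\in\At y$ such that $\scal{y-x}{\nu}$ and $\scal{x-y}{\mu}$ are both at least $s/k-\|h\|>0$. This contradicts \eqref{qm}. By symmetry $|s|\leq k\|h\|$, so $\Sigma_{e,k}$ lies in a Lipschitz graph over $e^\perp$. The last assertion holds because $\gra\At$ is closed and $S_X$ is compact.
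\end{proof}

\section{Intrinsically Lipschitz maps}\label{s:lip}

Put $d:=n-1$ and write $X=\RR^d\times\RR$. A \emph{jet} is a point of $J:=\RR^d\times\RR\times\RR^d$. For jets $\alpha=(\xi,t,p)$ and $\beta=(\eta,s,q)$ we set
\begin{align*}
D(\alpha,\beta)&:=s-t-\scal{\eta-\xi}{p},&
\delta(\alpha,\beta)&:=\max\big\{\|\eta-\xi\|,|D(\alpha,\beta)|^{1/2}\big\},\\
\tau(\alpha,\beta)&:=s-t-\tfrac12\scal{\eta-\xi}{p+q},&
\rho(\alpha,\beta)&:=\max\big\{\|(\eta-\xi,q-p)\|,|\tau(\alpha,\beta)|^{1/2}\big\}.
\end{align*}
The function $\tau$ is antisymmetric, and expansion gives
\[
|\tau(\alpha,\gamma)-\tau(\alpha,\beta)-\tau(\beta,\gamma)|\leq\tfrac12\rho(\alpha,\beta)\rho(\beta,\gamma).
\]
Hence $\rho$ is a metric on $J$. It is a standard metric of the Heisenberg group. Since $D-\tau=\frac12\scal{\eta-\xi}{q-p}$, we have
\begin{equation}\label{comp}
\tfrac12\delta(\alpha,\beta)\leq\rho(\alpha,\beta)\leq2\delta(\alpha,\beta)+\|q-p\|.
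\end{equation}

Let $E\subseteq X$ and $f\colon E\to\RR^d$. We write $D_f(a,b)$, $\delta_f(a,b)$ and $\rho_f(a,b)$ for the values of $D$, $\delta$ and $\rho$ at the jets $(a,f(a))$ and $(b,f(b))$. We say that $f$ is \emph{intrinsically Lipschitz} with constant $L$ if
\[
\|f(b)-f(a)\|\leq L\,\delta_f(a,b),\quad\forall a,b\in E.
\]
Such a map is continuous. The following is a case of \cite[Theorem~1.5]{Vit}, with a direct proof.

\begin{lemma}[Extension]\label{l:ext}
An intrinsically Lipschitz map on a nonempty subset of $X$ has an intrinsically Lipschitz extension to $X$.
\end{lemma}

\begin{proof}
Let $0<\kappa\le1$. Replacing $f(\xi,t)$ by $\kappa f(\kappa\xi,t)$ preserves $D_f$ and replaces $L$ by $\kappa L$. The inverse substitution multiplies a constant by at most $\kappa^{-2}$. So we may assume that $2L\sqrt d\leq\frac12$.

By \eqref{comp}, each coordinate of $(a,f(a))\mapsto f(a)$ is $2L$-Lipschitz for $\rho$. Fact~\ref{f:mcs} extends this map to a $\frac12$-Lipschitz map $\varphi\colon J\to\RR^d$. Since $\rho((a,p),(a,q))=\|p-q\|$, the map $p\mapsto\varphi(a,p)$ is a contraction for each $a\in X$. Its fixed point $g(a)$ equals $f(a)$ when $a\in E$. By \eqref{comp},
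\[
\|g(b)-g(a)\|\leq\tfrac12\rho_g(a,b)\leq\delta_g(a,b)+\tfrac12\|g(b)-g(a)\|,
\]
so $g$ is intrinsically Lipschitz.
\end{proof}

For the rest of this section, $f\colon X\to\RR^d$ is intrinsically Lipschitz with constant $L\geq1$. For $r>0$ define
\[
T_{a,r}(\xi,t):=a+\big(r\xi,\;r\scal{\xi}{f(a)}+r^2t\big),\qquad |(\xi,t)|:=\max\{\|\xi\|,|t|^{1/2}\}.
\]
The gauge $|\cdot|$ is subadditive, and the affine map $T_{a,r}$ has determinant $r^{n+1}$. The \emph{box}
\[
Q(a,r):=\{b\mid\delta_f(a,b)\leq r\}=T_{a,r}\{c\mid |c|\leq1\}
\]
has volume proportional to $r^{n+1}$. By \eqref{comp}, $\frac12\delta_f\leq\rho_f\leq(2+L)\delta_f$. So Fact~\ref{f:leb} applies to $\rho_f$. In particular, for every locally integrable $g$ and almost every $a$,
\begin{equation}\label{lebpt}
g\circ T_{a,r}\longrightarrow g(a)\quad\text{in $L^1_{\rm loc}$ as }r\downarrow0.
\end{equation}

\begin{lemma}[Volume distortion]\label{l:vol}
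Let $F\subseteq X$ be Borel, and let $\Theta\colon F\to X$ be continuous and injective. Suppose that
$\vol\Theta(F\cap Q(a,r))\leq Cr^{n+1}$ for all $a\in F$ and $0<r\leq1$.
Then there is a bounded Borel function $j\geq0$ such that $\vol\Theta(G)=\int_Gj$ for every Borel set $G\subseteq F$. Moreover,
\begin{equation}\label{dens}
j(a)=\lim_{r\downarrow0}\frac{\vol\Theta(F\cap Q(a,r))}{\vol Q(a,r)}\quad\text{for almost every }a\in F.
\end{equation}
\end{lemma}

\begin{proof}
A continuous injection maps Borel sets to Borel sets \cite[Theorem~15.1]{Kech}, so $G\mapsto\vol\Theta(G)$ is a measure. Let $U\supseteq G$ be open. By Fact~\ref{f:leb} there are disjoint $\rho_f$-balls in $U$, with centres $a_i\in G$ and radii $r_i\leq1/10$, such that the boxes $Q(a_i,10r_i)$ cover $G$. Hence
\[
\vol\Theta(G)\leq C\sum_i(10r_i)^{n+1}\leq C'\vol U,
\]
with $C'$ independent of $G$ and $U$. Thus $\vol\Theta(G)\leq C'\vol G$. The Radon--Nikod\'ym theorem and \eqref{lebpt} finish the proof.
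\end{proof}

We can now prove the Rademacher theorem of \cite[Theorem~1.1]{Vit}. As in that paper, we study blow-ups and conclude by connectedness. The blow-ups are identified here by the way certain shears distort volume.

\begin{theorem}[Vittone]\label{t:rad}
For almost every $a=(\xi,t)\in X$ there is a $d\times d$ matrix $M$ such that
\[
f(b)=f(a)+M(\eta-\xi)+o(\delta_f(a,b))\quad\text{as }b=(\eta,s)\to a.
\]
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the set of intrinsically Lipschitz maps $g\colon X\to\RR^d$ with constant $L$ and $g(0)=0$. These satisfy $\|g(c)\|\leq L|c|$ and are equicontinuous on bounded sets. So $\mathcal F$ is compact and metrizable under locally uniform convergence. Put
\[
f_{a,r}:=r^{-1}\big(f\circ T_{a,r}-f(a)\big).
\]
Then $D_{f_{a,r}}(b,c)=r^{-2}D_f(T_{a,r}b,T_{a,r}c)$, and hence $f_{a,r}\in\mathcal F$. We must show that, for almost every $a$, the maps $f_{a,r}$ converge to a map $(\xi,t)\mapsto M\xi$ as $r\downarrow0$.

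\emph{Step 1: Shears.} For a symmetric matrix $B$ and a map $g\colon X\to\RR^d$, define
\[
\Phi^g_B(c):=c+\big(Bg(c),\tfrac12\scal{Bg(c)}{g(c)}\big).
\]
Call $B$ \emph{small} if $\|B\|\leq1/(4L^2)$. For small $B$ and $g\in\mathcal F$ we have $|\Phi_B^g(c)-c|\leq\frac12|c|$, and so
\begin{equation}\label{proper}
\tfrac12|c|\leq|\Phi_B^g(c)|\leq\tfrac32|c|.
\end{equation}
Also $\Phi^g_B$ is onto. Indeed, given $b$, the map $c\mapsto b+c-\Phi_B^g(c)$ sends the compact convex set $\{c\mid |c|\leq2|b|\}$ into itself, and Brouwer's theorem applies.

A direct computation gives
\begin{equation}\label{equiv}
\Phi_B^f\circ T_{a,r}=T'_{a,r}\circ\Phi_B^{f_{a,r}},\quad\text{where }T'_{a,r}:=T_{a,r}-a+\Phi_B^f(a).
\end{equation}
Let $B$ be small. By \eqref{equiv}, $\Phi_B^f$ is onto. By \eqref{proper} and \eqref{equiv}, it takes the value $\Phi_B^f(a)$ only at $a$, and $\vol\Phi^f_B(Q(a,r))\leq(3/2)^{n+1}\vol Q(a,r)$. Lemma~\ref{l:vol} therefore provides a bounded $j_B$ with $\int\psi=\int(\psi\circ\Phi_B^f)\,j_B$ for all $\psi\in C_c(X)$. Rescaling by \eqref{equiv}, we get
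\begin{equation}\label{resc}
\int\psi=\int\big(\psi\circ\Phi_B^{f_{a,r}}\big)\,(j_B\circ T_{a,r}),\quad\forall\psi\in C_c(X).
\end{equation}

Now fix a point $a$ at which \eqref{lebpt} holds for $j_B$, for every small $B$ with rational entries. Almost every point has this property. Let $g\in\mathcal F$ be any cluster point of $f_{a,r}$ as $r\downarrow0$. By \eqref{proper}, the integrands in \eqref{resc} are supported in a fixed compact set. Passing to the limit, we obtain for all small rational $B$
\begin{equation}\label{const}
\int\psi=j_B(a)\int\psi\circ\Phi_B^g,\quad\forall\psi\in C_c(X).
\end{equation}
In particular $j_B(a)>0$.

\emph{Step 2: Every cluster point is linear.} Let $B$ be any rational symmetric matrix and $\psi\in C_c^1(X)$. For large $k\in\NN$, \eqref{const} gives
\[
k\int\big(\psi\circ\Phi^g_{B/k}-\psi\big)=k\Big(\frac1{j_{B/k}(a)}-1\Big)\int\psi .
\]
The left side converges as $k\to\infty$. Choosing $\psi$ with $\int\psi\neq0$ shows that the factor on the right converges too. So there is a number $m(B)$ such that
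\begin{equation}\label{weak}
\int\scal{\nabla_\xi\psi}{Bg}+\tfrac12\scal{Bg}{g}\,\partial_t\psi=-m(B)\int\psi,\quad\forall\psi\in C_c^1(X).
\end{equation}
The left side is linear in $B$. Hence \eqref{weak} holds for all symmetric $B$, with $m(B)=\tr(SB)$ for some symmetric matrix $S$.

Take $B=ee^{\mathsf T}$ with $\|e\|=1$, and put $u:=\scal{e}{g}$. Then \eqref{weak} reads
\[
\partial_eu+\partial_t(u^2/2)=\scal{Se}{e}.
\]
Since $u$ is continuous, this equation holds on each plane $(\xi+\RR e)\times\RR$. By Lemma~\ref{l:burg}, $u$ is independent of $t$ and has slope $\scal{Se}{e}$ in the direction $e$.

As $e$ is arbitrary, $g$ is independent of $t$, and $g_0(\xi):=g(\xi)-S\xi$ satisfies $\scal{g_0(\eta)-g_0(\xi)}{\eta-\xi}=0$ for all $\xi,\eta$. Since $g_0(0)=0$, it follows that $\scal{g_0(\xi)}{\eta}=-\scal{g_0(\eta)}{\xi}$. Thus $g_0$ is linear, and $g(\xi,t)=M\xi$ for a matrix $M$ with $\|M\|\leq L$.

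\emph{Step 3: There is only one cluster point.} For $g(\xi,t)=M\xi$ and small $B$, the map $\Phi^g_B$ has the constant Jacobian $\det(I+BM)>0$. By \eqref{const},
\[
\det(I+BM)=j_B(a)\quad\text{for all small rational }B.
\]
So the polynomial $B\mapsto\det(I+BM)$ on the symmetric matrices is the same for all cluster points. Its linear part determines each $M_{ik}+M_{ki}$. Its restriction to diagonal matrices determines each $M_{ii}M_{kk}-M_{ik}M_{ki}$. Therefore every entry of $M$ has at most two possible values, and there are finitely many cluster points.

The curve $r\mapsto f_{a,r}$ is continuous with values in the compact set $\mathcal F$. Hence its set of cluster points is nonempty and connected. It is thus a singleton.
\end{proof}

\begin{remark}\label{r:codim}
Theorem~\ref{t:rad} concerns graphs of codimension $d$ in the Heisenberg group $\mathbb H^d$, but it covers every codimension $k\leq m$ in $\mathbb H^m$. Model $\mathbb H^m$ by jets $(\xi,t,p',p'')$ with $p'\in\RR^k$. A graph $p'=\varphi(\xi,t,p'')$ satisfies the cone condition of \cite{FSS1} exactly when $f((\xi,p''),t):=(\varphi,p'',0)$ is intrinsically Lipschitz, with $d=2m-k$. \qede
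\end{remark}

\section{Structure of quasimonotone operators}\label{s:main}

We begin with the analogue of Minty's parametrization.

\begin{proposition}[Minty parametrization]\label{p:minty}
Let $A\colon X\To X$ be quasimonotone and $\lambda>0$. Then $(x,\nu)\mapsto x+\lambda\nu$ is a homeomorphism from $\gra\At$ onto a closed set $E_\lambda$. Write its inverse as $z\mapsto(R_\lambda z,\nu_\lambda(z))$. For all $z,z'\in E_\lambda$,
\begin{equation}\label{minty}
\|\nu_\lambda(z')-\nu_\lambda(z)\|\leq\frac2\lambda\|z'-z\|+\Big(\frac2\lambda\big|\scal{z'-z}{\nu_\lambda(z)}\big|\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $(x,\nu),(y,\mu)\in\gra\At$, and put $z:=x+\lambda\nu$ and $z':=y+\lambda\mu$. Since $\nu$ and $\mu$ are unit vectors,
\[
\scal{z'-z}{\nu}=\scal{y-x}{\nu}-\tfrac\lambda2\|\mu-\nu\|^2,\qquad
\scal{z-z'}{\mu}=\scal{x-y}{\mu}-\tfrac\lambda2\|\mu-\nu\|^2 .
\]
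By \eqref{qm}, one of these two numbers is at most $-\frac\lambda2\|\mu-\nu\|^2$. Hence
\[
\tfrac\lambda2\|\mu-\nu\|^2\leq|\scal{z'-z}{\nu}|+\|z'-z\|\,\|\mu-\nu\|.
\]
This gives injectivity and \eqref{minty}, and so continuity of the inverse. The set $E_\lambda$ is closed because $\gra\At$ is closed and $S_X$ is compact.
\end{proof}

To use Section~\ref{s:lip} we pass from directions to slopes. The map
\[
\nn(p):=\frac{(p,-1)}{\sqrt{1+\|p\|^2}}
\]
is a diffeomorphism from $\RR^d$ onto the open lower hemisphere. For $a,b\in X$ and $p,q\in\RR^d$,
\begin{equation}\label{slope}
\scal{b-a}{\nn(p)}=-\frac{D((a,p),(b,q))}{\sqrt{1+\|p\|^2}}.
\end{equation}
Let $\pi\colon X\to\RR^d$ be the projection onto the first factor.

\begin{lemma}[Directions and slopes]\label{l:chart}
Let $N\colon X\To S_X$ take values in the open lower hemisphere near $a$, and let $Na=\{\nn(p)\}$. Then $N$ is horizontally differentiable at $a$ if and only if, for some matrix $M$,
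\[
q=p+M\pi(b-a)+o\big(\delta((a,p),(b,q))\big)\quad\text{as }b\to a,\ \nn(q)\in Nb.
\]
The derivatives correspond through $\scal{Hh}{k}=\scal{M\pi h}{\pi k}/\sqrt{1+\|p\|^2}$ for $h,k\perp\nn(p)$.
\end{lemma}

\begin{proof}
Put $\nu:=\nn(p)$ and write $b-a=h+\sigma\nu$ with $h\perp\nu$. The map $\pi$ is an isomorphism from $\nu^\perp$ onto $\RR^d$, and $\pi(b-a)=\pi h+\sigma\pi\nu$. By \eqref{slope}, $\delta$ is comparable to $\|h\|+|\sigma|^{1/2}$ for $b$ near $a$, and $\pi(b-a)=\pi h+o(\delta)$. The derivative of $\nn$ at $p$ sends $w$ to the orthogonal projection of $(w,0)/\sqrt{1+\|p\|^2}$ onto $\nu^\perp$. Composing the two expansions with $\nn$ and with $\nn^{-1}$ gives the result.
\end{proof}

Here is our main theorem.

\begin{theorem}[Mignot's theorem for quasimonotone operators]\label{main}
Let $A\colon X\To X$ be quasimonotone. There is a Borel set $G_A\subseteq D_A$ with $\vol(D_A\setminus G_A)=0$ such that the following hold.
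\begin{enumerate}
\item\label{m1} $\At$ is horizontally differentiable at every $x\in G_A$. Its horizontal derivative $H(x)$ is unique and monotone.
\item\label{m2} If $A$ is cyclically quasimonotone, then $H(x)$ is symmetric for every $x\in G_A$.
\item\label{m3} For every compact set $K\subseteq X$ and every $\lambda>0$,
\begin{equation}\label{steiner}
\int_{K\cap G_A}\det\big(I+\lambda H(x)\big)\,dx\leq\vol(K+\lambda B_X),
\end{equation}
where the determinant is taken on the hyperplane orthogonal to $\At x$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume $D_A\neq\varnothing$. Fix $\lambda>0$ and write $R:=R_\lambda$. We construct a set $G_A$ with properties \ref{m1} and \ref{m2} for which \eqref{steiner} holds with this $\lambda$. That suffices, because by uniqueness the derivatives obtained from two values of $\lambda$ agree almost everywhere.

\emph{Step 1: Localization.} Since $\nu_\lambda$ is continuous, $E_\lambda$ is covered by countably many open balls $U$ of radius at most $\frac12$ with the following property. After a rotation depending on $U$, we have $\nu_\lambda=\nn\circ f$ on $E:=E_\lambda\cap U$, with $\|f\|\leq1$.

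Fix such a ball. Below, $C$ denotes constants that may depend on $\lambda$. For $z,z'\in E$ we have $|D_f(z,z')|\leq2$, and so
\[
\|z'-z\|\leq2\|\pi(z'-z)\|+|D_f(z,z')|\leq C\delta_f(z,z').
\]
Together with \eqref{minty} and \eqref{slope}, this shows that $f$ is intrinsically Lipschitz on $E$. We extend $f$ to $X$ by Lemma~\ref{l:ext} and use the boxes $Q(z,r)$ of the extension.

Let $\Sigma$ be as in Lemma~\ref{l:single}, and put $F:=\{z\in E\mid Rz\notin\Sigma\}$. This is a Borel set on which $R$ is continuous and injective. Every $x\in D_A\setminus\Sigma$ has exactly one preimage under $R$, and that preimage lies in $F$ for one of our balls.

\emph{Step 2: The exceptional set.} For $z,z'\in E$ we use the notation
\[
\nu:=\nu_\lambda(z),\qquad w:=\nu_\lambda(z')-\nu,\qquad z'-z=h+\sigma\nu\quad(h\perp\nu),
\]
and $P$ denotes the orthogonal projection onto $\nu^\perp$. Since $\scal{w}{\nu}=-\frac12\|w\|^2$,
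\begin{equation}\label{Rid}
Rz'-Rz=(h-\lambda Pw)+\big(\sigma+\tfrac\lambda2\|w\|^2\big)\nu .
\end{equation}
If $z'\in Q(z,r)$ and $r\leq1$, then $\|h\|+\|w\|\leq Cr$ and $|\sigma|\leq r^2$. So $R(E\cap Q(z,r))$ lies in a cylinder of radius $Cr$ and height $Cr^2$. Lemma~\ref{l:vol} thus applies to $R$ on $F$. Let $j$ be the resulting density.

Choose a Borel set $F_0\subseteq F$ with $\vol(F\setminus F_0)=0$, at each point of which \eqref{dens} holds, \eqref{lebpt} holds for the characteristic function of $E$, and $f$ has the expansion of Theorem~\ref{t:rad}. Let $z\in F_0$. By Lemma~\ref{l:chart} there is a linear map $M=M(z)$ of $\nu^\perp$ such that
\begin{equation}\label{wexp}
w=Mh+o\big(\|h\|+|\sigma|^{1/2}\big)\quad\text{as }z'\to z\text{ in }E.
\end{equation}
The map $M(z)$ depends measurably on $z$, as it is computed from the limit of $f_{z,1/k}$.

At scale $r$, we give the points $z+rh+r^2\sigma\nu$ and $Rz+rh+r^2\sigma\nu$ the \emph{rescaled coordinates} $(h,\sigma)\in\nu^\perp\times\RR$. By \eqref{Rid} and \eqref{wexp}, in these coordinates the restriction of $R$ to $E$ differs from
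\[
\Lambda(h,\sigma):=\big((I-\lambda M)h,\ \sigma+\tfrac\lambda2\|Mh\|^2\big)
\]
by an error that tends to $0$ as $r\downarrow0$, uniformly on bounded sets. By \eqref{slope}, the box $Q(z,r)$ becomes
\[
K_r:=\big\{(h,\sigma)\mid\|\pi h+r\sigma\pi\nu\|\leq1,\ |\sigma|\leq(1+\|f(z)\|^2)^{-1/2}\big\}.
\]
The set $K_r$ has the same volume as $K_0$ and lies within distance $O(r)$ of it. So the rescaled image of $E\cap Q(z,r)$ eventually lies in any given neighbourhood of the compact set $\Lambda(K_0)$. That set has volume $|\det(I-\lambda M)|\vol K_0$. By \eqref{dens},
\begin{equation}\label{jac}
j(z)\leq|\det(I-\lambda M(z))|,\quad\forall z\in F_0 .
\end{equation}

Put $F_1:=\{z\in F_0\mid\det(I-\lambda M(z))\neq0\}$. By \eqref{jac}, $\vol R(F\setminus F_1)=0$. Let $G_A$ be the union of the sets $R(F_1)$ over our countably many balls. It is Borel, and $\vol(D_A\setminus G_A)=0$ by Lemma~\ref{l:single}.

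\emph{Step 3: Differentiability.} Let $z\in F_1$ and $x:=Rz$, so that $\At x=\{\nu\}$. Let $y=x+h_0+\sigma_0\nu$ tend to $x$, with $h_0\perp\nu$, and let $\mu\in\At y$. By Lemma~\ref{l:single}, $w=\mu-\nu\to0$. Hence $z':=y+\lambda\mu$ tends to $z$ and eventually lies in $E$. By \eqref{Rid},
\[
h=h_0+\lambda Pw,\qquad\sigma=\sigma_0-\tfrac\lambda2\|w\|^2 .
\]
Put $\theta:=\|h_0\|+|\sigma_0|^{1/2}$. Substitution in \eqref{wexp} gives
\[
(I-\lambda M)Pw=Mh_0+o(\theta+\|w\|).
\]
Since $\|w-Pw\|=\frac12\|w\|^2$, we get $w=Hh_0+o(\theta+\|w\|)$, where
\begin{equation}\label{Hdef}
H:=(I-\lambda M)^{-1}M,\qquad\text{and so}\qquad I+\lambda H=(I-\lambda M)^{-1}.
\end{equation}
It follows that $\|w\|=O(\theta)$, and then that $w=Hh_0+o(\theta)$. This is \eqref{hd}.

\emph{Step 4: Uniqueness, monotonicity and symmetry.} The set $E$ has density one at $z$ in the sense of \eqref{lebpt}. So every pair $(h,\sigma)$ is the limit, as $r\downarrow0$, of the rescaled coordinates of points of $E$. As $\Lambda$ is a bijection, the same is true of $D_A$ at $x$. That is, for every $(h,\sigma)\in\nu^\perp\times\RR$ there are points
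\begin{equation}\label{thick}
y^r=x+rh^r+r^2\sigma^r\nu\in D_A,\quad\text{with } h^r\perp\nu\text{ and }(h^r,\sigma^r)\to(h,\sigma).
\end{equation}
By \eqref{hd}, any $\mu^r\in\At y^r$ satisfies $\mu^r=\nu+rHh+o(r)$. Hence $H$ is unique.

Suppose that a cycle $h_1,\dots,h_m,h_{m+1}=h_1$ in $\nu^\perp$ has
\[
c:=\sum_{i=1}^m\scal{Hh_i}{h_{i+1}-h_i}>0.
\]
Choose real numbers $\sigma_1,\dots,\sigma_m,\sigma_{m+1}=\sigma_1$ with
\[
\scal{Hh_i}{h_{i+1}-h_i}+\sigma_{i+1}-\sigma_i=c/m,\quad i=1,\dots,m.
\]
Take $y_i^r$ as in \eqref{thick} for $(h_i,\sigma_i)$, with $y^r_{m+1}:=y^r_1$, and take $\mu_i^r\in\At y_i^r$. Then
\[
\scal{y^r_{i+1}-y^r_i}{\mu^r_i}=r^2c/m+o(r^2)>0
\]
for all $i$, once $r$ is small. For $m=2$ this contradicts \eqref{qm}, so $H$ is monotone. If $A$ is cyclically quasimonotone, it is impossible for every $m$, and $H$ is symmetric by Fact~\ref{f:cyc}. This proves \ref{m1} and \ref{m2}.

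\emph{Step 5: The integral bound.} Since $H$ is monotone, $\det(I+\lambda H)>0$. By \eqref{jac} and \eqref{Hdef}, every Borel set $G\subseteq F_1$ satisfies
\[
\int_{R(G)}\det(I+\lambda H(x))\,dx=\int_G\frac{j(z)}{|\det(I-\lambda M(z))|}\,dz\leq\vol G .
\]
Now $R^{-1}(K\cap G_A)$ is a subset of $K+\lambda B_X$. It is a countable disjoint union of Borel sets, each contained in one of the sets $F_1$. Summing over them gives \eqref{steiner}.
\end{proof}

\begin{corollary}[Integrability of the derivative]
In Theorem~\ref{main}, the symmetric part of $H$ is integrable, and its skew part is square integrable, on every bounded measurable subset of $G_A$.
\end{corollary}

\begin{proof}
Write $H$ in an orthonormal basis of $\nu^\perp$, and let $W$ be its skew part. Every principal minor of a monotone matrix is nonnegative, and the minor with indices $i<k$ is at least $W_{ik}^2$. Hence $\det(I+H)\geq\tr H+\sum_{i<k}W_{ik}^2$. The trace bounds the norm of the symmetric part, which is positive semidefinite. Now use \eqref{steiner}.
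\end{proof}

\begin{remark}
Conversely, every intrinsically Lipschitz graph becomes quasimonotone after a shear. Let $f$ have constant $L$, and put $\Delta:=\|\pi(b-a)\|$. If $D_f(a,b)=-\alpha$ and $D_f(b,a)=-\beta$ are both negative, then
\[
\alpha+\beta=-\scal{\pi(b-a)}{f(b)-f(a)}\leq L\Delta(\Delta+\sqrt\alpha)\leq\alpha+\kappa\Delta^2,
\]
where $\kappa:=L+L^2/4$. So in all cases $\max\{D_f(a,b),D_f(b,a)\}\geq-\kappa\Delta^2$. The shear $(\xi,t,p)\mapsto(\xi,t+\kappa\|\xi\|^2,p+2\kappa\xi)$ adds $\kappa\Delta^2$ to $D$. By \eqref{slope}, the directions $\nn(p)$ of the sheared graph satisfy \eqref{qm}. Thus Theorem~\ref{main} implies Theorem~\ref{t:rad} in turn, just as Mignot's theorem implies Rademacher's. \qede
\end{remark}

We now show that a quasimonotone operator can be recovered from its points of horizontal differentiability, away from its stationary points. The formula and the separation argument are modelled on \cite[Theorem~4.7]{BY}.

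\begin{theorem}[Reconstruction]\label{recon}
Let $A\colon X\To X$ be quasimonotone, and suppose that $C:=D_A$ is convex with $\inte C\neq\varnothing$. Let $S$ be a dense subset of $C$, for instance $S=G_A$. If $x\in C$ and $0\notin N_C(x)+\conv\At_S(x)$, then
\begin{equation}\label{rec}
Ax\subseteq N_C(x)+\cone\At_S(x).
\end{equation}
Equality holds if $A$ is maximal among the quasimonotone operators $B$ with $D_B\subseteq C$.
\end{theorem}

\begin{proof}
Let $K$ denote the right side of \eqref{rec}. The set $\At_S(x)$ is nonempty and compact, so $N_C(x)+\conv\At_S(x)$ is closed and convex. Separating it from $0$, we find $v_0\in T_C(x)$ with $\max\scal{v_0}{\At_S(x)}<0$. After a small perturbation, $v_0\in\inte T_C(x)$. If a sequence $n_k+s_kw_k$ converges, where $n_k\in N_C(x)$, $s_k\geq0$ and $w_k\in\conv\At_S(x)$, then pairing with $v_0$ shows that $(s_k)$ is bounded. Hence $K$ is a closed convex cone.

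Suppose that $x^*\in Ax\setminus K$. Choose $v$ with $\scal{v}{x^*}>0\geq\sup\scal{v}{K}$. Adding a small positive multiple of $v_0$, we may assume that
\[
\scal{v}{x^*}>0,\qquad v\in\inte T_C(x),\qquad\max\scal{v}{\At_S(x)}<0.
\]
By Fact~\ref{f:tan} and the density of $S$, there are $t_k\downarrow0$ and $v_k\to v$ with $x+t_kv_k\in S$. Pick $\nu_k\in\At(x+t_kv_k)$. For large $k$ we have $\scal{v_k}{x^*}>0$, and so $\scal{v_k}{\nu_k}\geq0$ by quasimonotonicity. A cluster point $\nu$ of $(\nu_k)$ lies in $\At_S(x)$ and satisfies $\scal{v}{\nu}\geq0$. This contradiction proves \eqref{rec}.

Finally let $x^*\in K$, and let $(y,y^*)\in\gra A$ satisfy $y^*\neq0$ and $\scal{y-x}{x^*}>0$. Since $y\in C$, some $\nu\in\At_S(x)\subseteq\At x$ has $\scal{y-x}{\nu}>0$. Hence $\scal{y-x}{y^*}\geq0$. So adding $(x,x^*)$ to $\gra A$ preserves \eqref{qm}, and maximality gives $x^*\in Ax$.
\end{proof}

\begin{remark}
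The hypothesis on $x$ cannot be dropped. On $\RR^2$ let $Ax:=\{(\sgn x_1,0)\}$ if $x_1\neq0$, and $Ax:=\{(0,1)\}$ if $x_1=0$. Then $A$ is quasimonotone, and $\At_S(0)=\{\pm(1,0)\}$ for $S=\{x\mid x_1\neq0\}$. So \eqref{rec} fails at $0$. \qede
\end{remark}

\section{Applications and examples}\label{s:app}

We first check that Theorem~\ref{main} contains Mignot's theorem.

\begin{example}[Monotone operators]
Let $T\colon\RR^d\To\RR^d$ be monotone, and put $A(\xi,t):=T\xi\times\{-1\}$. The two numbers in \eqref{qm} have a nonpositive sum, so $A$ is quasimonotone. By Fubini's theorem, for almost every $\xi\in\dom T$ there is $t$ with $(\xi,t)\in G_A$. Then $T\xi$ is a singleton $\{p\}$. Apply Lemma~\ref{l:chart} at the points $b=(\eta,t+\scal{\eta-\xi}{p})$, where $D=0$. We obtain $q=p+M(\eta-\xi)+o(\|\eta-\xi\|)$ for $q\in T\eta$. \qede
\end{example}

Let $C$ be a convex set and $x\in\bd C$. We say that $\bd C$ is \emph{twice differentiable} at $x$ if, for some $\nu\in S_X$, the set $\overline C$ coincides near $x$ with $\{x+h-s\nu\mid h\perp\nu,\ s\geq\varphi(h)\}$, where $\varphi$ is convex and
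\[
\varphi(h)=\tfrac12\scal{Hh}{h}+o(\|h\|^2)
\]
for a symmetric linear map $H$ of $\nu^\perp$.

\begin{theorem}[Alexandrov's theorem for nested convex sets]\label{t:alex}
Let $\mathcal C$ be any family of closed convex subsets of $X$ that is totally ordered by inclusion. There is a single Lebesgue null set $Z\subseteq X$ such that, for every $C\in\mathcal C$, the boundary of $C$ is twice differentiable at every point of $(\bd C)\setminus Z$.
\end{theorem}

\begin{proof}
Put $Ax:=\bigcup\{N_C(x)\mid x\in C\in\mathcal C\}$. Given a cycle with $x_i^*\in N_{C_i}(x_i)$, choose $i$ for which $C_i$ is largest. Then $x_{i+1}\in C_i$, so $\scal{x_{i+1}-x_i}{x_i^*}\leq0$. Thus $A$ is cyclically quasimonotone. Let $Z:=D_A\setminus G_A$.

Let $C\in\mathcal C$ and $x\in(\bd C)\setminus Z$. Since $N_C(x)\neq\{0\}$, we have $x\in G_A$ and $N_C(x)=\RR_+\nu$, where $\At x=\{\nu\}$. Hence $\inte C\neq\varnothing$ and $-\nu\in\inte T_C(x)$. So near $x$ the set $C$ has the form above, for a convex function $\varphi$ that is finite near $0$ and satisfies $\varphi\geq\varphi(0)=0$.

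Let $h\to0$ and $q\in\partial\varphi(h)$. The vector $\mu:=(\nu+q)/\|\nu+q\|$ is normal to $C$ at $x+h-\varphi(h)\nu$. So $\mu\to\nu$, $q\to0$ and $\mu-\nu=q+o(\|q\|)$. By convexity, $0\leq\varphi(h)\leq\|q\|\,\|h\|$. Therefore \eqref{hd} gives
\[
q=H(x)h+o(\|h\|+\|q\|),\qquad\text{and hence}\qquad q=H(x)h+o(\|h\|).
\]
Integration along the segment $[0,h]$ yields the expansion of $\varphi$. The map $H(x)$ is symmetric by Theorem~\ref{main}.
\end{proof}

\begin{corollary}[Quasiconvex functions]\label{c:qc}
Let $u\colon X\to[-\infty,+\infty]$ be quasiconvex. Then almost every $x\in X$ is either a local maximizer of $u$ or a point at which the boundary of $\{y\mid u(y)\leq u(x)\}$ is twice differentiable.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:alex} to the closures of the sublevel sets. A convex subset of $X$ and its closure have the same boundary.
\end{proof}

\begin{remark}
The classical theorem of Alexandrov discards a null set in each boundary separately. Krylov's parabolic version \cite{Kry} works almost everywhere with respect to a parametrization of the family. Neither controls the Lebesgue measure of the exceptional points in $X$, because Fubini's theorem can fail for a foliation by convex hypersurfaces. In Katok's example \cite{Mil}, a set of full measure meets each leaf at most once. The leaves there are graphs of analytic functions with locally uniform bounds, so locally they all become convex after a fixed quadratic function is added. \qede
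\end{remark}

We turn to consumer demand. Let $\Omega\subseteq\RR^\ell\times\RR$ be a set of price--income pairs. A \emph{demand correspondence} assigns to each $(p,w)\in\Omega$ a nonempty set $\mathcal D(p,w)$ of bundles $x\in\RR^\ell$ with $\scal{p}{x}=w$. A \emph{strict cycle} of length $m$ consists of bundles $x_i\in\mathcal D(p_i,w_i)$ such that $\scal{p_{i+1}}{x_i}<w_{i+1}$ for all $i$ modulo $m$. The weak axiom of revealed preference, even in its weak form \cite{KMS}, excludes strict cycles of length two. Maximization of a locally nonsatiated utility function excludes all strict cycles.

\begin{corollary}[The Slutsky matrix exists almost everywhere]\label{c:slut}
Let $\mathcal D$ be a demand correspondence with no strict cycle of length two. For almost every $(p,w)\in\Omega$, the set $\mathcal D(p,w)$ is a singleton $\{x\}$, and there is a matrix $S$ with $\scal{Sv}{v}\leq0$ for all $v$ such that
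\[
x'=x+S(p'-p)+o\big(\|p'-p\|+|w'-\scal{p'}{x}|^{1/2}\big),\quad\text{for }x'\in\mathcal D(p',w'),
\]
as $(p',w')\to(p,w)$ in $\Omega$. If $\mathcal D$ has no strict cycles at all, then $S$ is symmetric.
\end{corollary}

\begin{proof}
Put $A(p,-w):=\{(-x,-1)\mid x\in\mathcal D(p,w)\}$. We have
\[
\big\langle(p',-w')-(p,-w),\,(-x,-1)\big\rangle=w'-\scal{p'}{x}.
\]
So $A$ is quasimonotone, and it is cyclically quasimonotone when there are no strict cycles. Apply Theorem~\ref{main} and Lemma~\ref{l:chart}, with slope $-x$, and put $S:=-M$.
\end{proof}

In particular, when $\Omega$ is open, the compensated demand $p'\mapsto\mathcal D(p',\scal{p'}{x})$ is differentiable at $p$ with derivative $S$. For smooth demand this derivative is the usual Slutsky matrix.

Our last example shows that the square root in \eqref{hd} cannot be improved at even one point, and even for gradients of $C^1$ quasiconvex functions.

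\begin{example}[The exponent $1/2$ is optimal]\label{ex:sharp}
Let $\omega\colon\left]0,+\infty\right[\to\left]0,+\infty\right[$ be nondecreasing, with $\omega(s)/\sqrt s\to0$ as $s\downarrow0$. There is a $C^1$ quasiconvex function $u$ on $\RR^2$, without critical points, such that $\nu:=\nabla u/\|\nabla u\|$ satisfies
\[
\limsup_{s\to0}\frac{\|\nu(\xi,t+s)-\nu(\xi,t)\|}{\omega(|s|)}=+\infty,\quad\forall(\xi,t)\in\RR^2 .
\]
We may enlarge $\omega$ so that $\omega(s)\geq s$. Then $\nu$ is nowhere differentiable, and at no point can the remainder in \eqref{hd} be replaced by $O(\|h\|+\omega(|\sigma|))$.
\end{example}

\begin{proof}
Put $\varepsilon_k:=2^{-k-1}$ and $\lambda_0:=1$. Since $\lambda\,\omega(5\lambda^{-2})\to0$ as $\lambda\to\infty$, we can choose $\lambda_k$ for $k\geq1$ with
\[
\lambda_k\geq8\lambda_{k-1}/\varepsilon_k\qquad\text{and}\qquad\varepsilon_k/(2\lambda_k)\geq k\,\omega(5\lambda_k^{-2}).
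\]
Define
\[
F(\xi,c):=c+\xi^2+\sum_{k\geq1}\varepsilon_k\lambda_k^{-2}\sin(\lambda_k\xi+\lambda_k^2c).
\]
Then $F$ is $C^1$, with $\frac12\leq\partial_cF\leq\frac32$ and $\partial_\xi^2F\geq\frac32$. So $u(\xi,F(\xi,c)):=-c$ defines a $C^1$ function on $\RR^2$ without critical points. Its sublevel sets are the epigraphs of the convex functions $F(\cdot,c)$. At the point $(\xi,F(\xi,c))$ we have $\nu=\nn(p(\xi,c))$, where
\[
p(\xi,c)=2\xi+\sum_{k\geq1}\varepsilon_k\lambda_k^{-1}\cos(\lambda_k\xi+\lambda_k^2c).
\]
Fix $(\xi,c)$ and $k$. Choose $c'$ with $|c'-c|\leq\pi\lambda_k^{-2}$ for which the $k$th cosine changes by at least $1$. Then
\[
|p(\xi,c')-p(\xi,c)|\geq\frac{\varepsilon_k}{\lambda_k}-\frac{\pi}{\lambda_k^2}\sum_{i<k}\varepsilon_i\lambda_i-2\sum_{i>k}\frac{\varepsilon_i}{\lambda_i}
\geq\frac{\varepsilon_k}{2\lambda_k}.
\]
The increment $s:=F(\xi,c')-F(\xi,c)$ satisfies $0<|s|\leq5\lambda_k^{-2}$. So the slope changes by at least $k\,\omega(|s|)$. Since $\nn$ is a diffeomorphism, letting $k\to\infty$ completes the proof.
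\end{proof}

\end{document}
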